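\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\proj}{\mathbb P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Sectional genus and weighted blow-ups]{Sectional Genus, Complete Intersections\\ and Weighted Blow-ups}
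\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(Z,P)$ be a normal Gorenstein singularity of dimension $n$ which has a reduced curve section of genus $g$. We prove that either $Z$ is a complete intersection, or it fails to be one along a set of codimension at most $4g+3$. In particular, if the singularity is isolated and $n\geq 4g+4$, it is a complete intersection. The bound is independent of the multiplicity and of the embedding dimension, and it is sharp for $g=1$.

As an application we describe the divisorial contractions to a point, from a terminal variety of dimension $n\geq4$, with nef value $n-3$. They are all weighted blow-ups, with weights in a short list. If the point is an isolated singularity and $n\geq 8$, it is a cyclic quotient of a complete intersection of codimension at most two.
\end{abstract}

\maketitle

\section{Introduction}

Let $(Z,P)$ be a normal Gorenstein germ of complex space, of dimension $n\geq2$. A \emph{curve section} of $Z$ is a one-dimensional subgerm $C=(t_1=\dots=t_{n-1}=0)$; the functions $t_i$ need not be general. If $C$ is reduced, with $r$ branches and delta invariant $\delta$, its \emph{genus} is
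$$g(C)=\delta-r+1 .$$
This is the genus of a nearby smooth fibre of $(t_1,\dots,t_{n-1})$. For a general linear section of a cone it is the sectional genus of the base.

The Apollonius method recovers $Z$ from its sections. A complete intersection is a section of isolated singularities of arbitrarily large dimension. For any other singularity one would like to know, in the spirit of Hartshorne's conjecture \cite{Ha}, where such a tower has to stop. Our main result gives an answer which depends only on the genus.

\begin{theorem}\label{main}
Let $(Z,P)$ be a normal Gorenstein singularity of dimension $n$ with a reduced curve section of genus $g$. Assume that $(Z,P)$ is not a complete intersection. Then the set of points where $Z$ is not a complete intersection has dimension at least $n-(4g+3)$ at $P$.

In particular, if the singularity is isolated, then $n\leq 4g+3$.
\end{theorem}

Criteria of this type are known in terms of the number of equations \cite{Fa} or of the linkage class \cite{HU}; see also the Babylonian tower theorems of \cite{Fl}. The genus does not bound the number of equations, the embedding codimension or the multiplicity. All three are unbounded already for $g=1$.

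To state the case $g=1$, call a singularity of positive dimension \emph{del Pezzo of degree $d\geq3$} if its tangent cone is reduced and Gorenstein, with $h$-polynomial $1+(d-2)u+u^2$. Simple elliptic and cusp singularities of multiplicity $d\geq 3$ are of this kind (see \cite{La}, \cite{Sa}).

\begin{corollary}\label{dP}
Let $(Z,P)$ be a normal singularity which, cut by a regular sequence, gives a del Pezzo singularity of degree $d\geq5$. Then $Z$ fails to be a complete intersection along a set of codimension at most $7$.
\end{corollary}

This is a local counterpart of T. Fujita's theorem that del Pezzo manifolds of degree at least five have dimension at most six \cite{Fuj}. The cone over the Grassmannian $Gr(2,5)$ shows that $7$ cannot be lowered.

\bigskip
We apply the Theorem to the Minimal Model Program with scaling on polarized pairs. Let $f:X\to Z$ be a local projective contraction which contracts a prime divisor $E$ to a point $P$ and is an isomorphism elsewhere. Assume that $X$ is terminal and that $X$ and $Z$ are $\Q$-factorial. For an $f$-ample Cartier divisor $L$, the \emph{nef value} is the number $\tau$ with $K_X+\tau L\equiv_f0$.

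M. Andreatta and L. Tasin proved that for $\tau>n-2$ the map $f$ is a weighted blow-up of a smooth point \cite{AT1}. They also constructed terminal divisors in $|L|$ for $\tau>n-3$ \cite{AT2}. The range $\tau>n-3$ is the subject of \cite{An}, the starting point of this paper. There $P$ is a hyperquotient singularity, and the description of $f$ rests on the classification of terminal contractions of threefolds. A recent hyperquotient criterion in dimension four \cite{NS} also goes through a compound Du Val section. At $\tau=n-3$ the threefold section of $Z$ is strictly canonical, and $P$ need not be a hyperquotient singularity. We determine what happens in this case.

Let $(\tilde Z,0)\subset(\C^N,0)$ be a germ, invariant under a finite group $G$ of diagonal matrices, and let $\sigma$ be a vector of $N$ positive integers. Let $I^\sigma(j)$ be the ideal generated by the monomials of $\sigma$-weight at least $j$. By the \emph{$\sigma$-blow-up of $\tilde Z/G$} we mean the quotient by $G$ of $\Proj\bigoplus_{j\geq0}I^\sigma(j)\cO_{\tilde Z}\to\tilde Z$.

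\begin{theorem}\label{MMP}
Let $f:X\to Z$ be as above, with $n=\dim X\geq4$ and $\tau=n-3$. Then $(Z,P)\cong(\tilde Z,0)/G$, where $G$ acts freely in codimension one, and $f$ is the $\sigma$-blow-up. The weight is $\sigma=(w,b,\dots,b)$, with $b$ repeated $n-3$ times, and one of the following holds.

\smallskip
\begin{center}
\begin{tabular}{cllc}
 & $w$ & equations of $\tilde Z$ & $b$\\ \hline
$(1)$ & $(1,1,1)$ & none & $\leq2$\\
$(2)$ & $(1,1,1,1)$ & one, of weight $2$ & $\leq2$\\
$(3)$ & $(1,1,2,3)$ & one, of weight $6$ & $\leq6$\\
$(4)$ & $(1,1,1,2)$ & one, of weight $4$ & $\leq4$\\
$(5)$ & $(1,1,1,1)$ & one, of weight $3$ & $\leq3$\\
$(6)$ & $(1,1,1,1,1)$ & two, of weight $2$ & $\leq2$\\
$(7)$ & $(1,\dots,1)$ & $\tilde Z$ is del Pezzo of degree $d\geq5$ & $1$
\end{tabular}
\end{center}

\smallskip
If $P$ is an isolated singularity and $n\geq8$, then case $(7)$ does not occur and $G$ is cyclic. Thus $(Z,P)$ is a cyclic quotient of a complete intersection of codimension at most two.
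\end{theorem}

No classification of threefold contractions is used. We do not treat $\tau<n-3$, and we do not know the best constant in Theorem \ref{main} for $g\geq2$.

\medskip
To prove Theorem \ref{main} we view $Z$ as a family of curves. All but at most $2g-2$ branches of $C$ have conductor exponent two. Such a branch can be completed to a rational curve and contracted crepantly, in the whole family. In this way we reach a curve with boundedly many branches, whose smoothings are controlled by a formula of P. Deligne. The contraction is modelled on the forgetful maps between moduli spaces of Gorenstein curves of genus one, studied by D. I. Smyth \cite{Sm} and by Y. Lekili and A. Polishchuk \cite{LP}. The construction of the ladder in Section \ref{s_mmp} follows the method of \cite{Am} and \cite{AT2}.

\section{Gorenstein curve singularities}\label{s_curves}

Let $(C,P)$ be a reduced Gorenstein curve singularity with branches $B_1,\dots,B_r$. Let $\eta$ be a generator of $\omega_C$, seen as a meromorphic form on the normalization.

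\begin{definition}
The \emph{conductor exponent} $c(B_i)$ is the order of the pole of $\eta$ on the normalization of $B_i$. A branch is \emph{short} if $c(B_i)=2$. We write $s(C,P)$ for the number of short branches.
\end{definition}

Since $C$ is Gorenstein, $\sum c(B_i)=2\delta$. Let $B$ be a branch and $C'$ the union of the others. The forms in $\omega_C$ which vanish on $C'$ make up $\omega_B$, that is $\omega_B=I_{C'}\eta$. Comparing colengths on the normalization of $B$ gives
\begin{equation}\label{cond}
c(B)=2\delta(B)+\operatorname{length}(B\cap C').
\end{equation}
In particular a short branch is smooth as soon as $r\geq2$.

\begin{lemma}\label{count}
Assume that $C$ is neither smooth nor a node, and put $g=g(C)$, $s=s(C,P)$. Then $r\leq 2g-2+s$. Hence the Milnor number $\mu=2\delta-r+1$ satisfies $\mu\leq 4g-3+s$.
\end{lemma}

\begin{proof}
If $c(B)=0$ for some branch, then $C$ is smooth by (\ref{cond}). If $c(B)=1$, then $B$ is smooth and $I_B+I_{C'}=\fm_C$, so $\omega_{C'}=I_B\eta\cong\fm_{C'}$. It follows that $\operatorname{End}(\fm_{C'})=\cO_{C'}$, so $C'$ is smooth and $C$ is a node.

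Therefore $c(B_i)\geq2$ for all $i$. Since $\sum(c(B_i)-2)=2\delta-2r=2g-2$, at most $2g-2$ branches are not short. Finally $\mu=2g+r-1$.
\end{proof}

\begin{lemma}\label{four}
If $(C,P)$ is a complete intersection, then $s(C,P)\leq4$.
\end{lemma}

\begin{proof}
We may assume that $r\geq5$ and that there is a short branch. Write $C=(\varphi_2=\dots=\varphi_k=0)\subset\C^k$ with $\varphi_i\in\fm^2$. Choose $x_1$ to be a coordinate on every smooth branch. Then $\eta=dx_1/J$, where $J=\det(\partial\varphi_i/\partial x_j)_{2\leq i,j\leq k}$, so $J$ has order two on each short branch.

Since $J\in\fm^{k-1}$, we get $k\leq3$. If $k=2$, then $\varphi_2$ has multiplicity at most three, against $r\geq5$. So $k=3$.

Let $q_2,q_3$ be the quadratic parts of the equations. They vanish at the tangent direction $v\in\proj^2$ of a short branch, while their Jacobian with respect to $x_2,x_3$ does not. Thus $v$ is a transversal intersection point of two conics, and there are at most four such points. On the blow-up of the origin the functions $\varphi_2/x_1^2$, $\varphi_3/x_1^2$ define a curve which is smooth at $v$. Hence only one branch has direction $v$.
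\end{proof}

By a \emph{smoothing} of $(C,P)$ we mean a flat map of germs $(\cC,P)\to(T,0)$ with central fibre $C$, where $T$ is smooth of any dimension and the general fibre is smooth. We always take representatives such that the set of singular points of the fibres is finite over $T$, with $P$ as its only point over $0$.

We use the following consequence of Deligne's formula \cite{De}, due to G.-M. Greuel \cite[Theorem 2.5]{Gr}: \emph{every smoothing component of the semiuniversal base of a reduced Gorenstein curve singularity has dimension at most $\mu$.}

\begin{proposition}\label{deligne}
Let $\cC\to T$ be a smoothing of $(C,P)$. There is a germ $(T',0)\subset(T,0)$ of codimension at most $\mu$ such that, for all $t\in T'$, the fibre $C_t$ has a singularity isomorphic to $(C,P)$.
\end{proposition}

\begin{proof}
The family is induced by a map from $T$ to the semiuniversal base. Since $T$ is irreducible and the general fibre is smooth, the image lies in a smoothing component. Take as $T'$ the preimage of the origin.
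\end{proof}

\section{Forgetting a branch}\label{s_forget}

In this section we replace $\mu$, in Proposition \ref{deligne}, by a number which depends only on the genus. We start with a single curve.

\begin{lemma}\label{contract}
Let $D=\Gamma\cup D'$ be a connected, reduced, Gorenstein projective curve. Assume that $\Gamma\cong\proj^1$ is a component with $\deg\omega_D|_\Gamma=0$ and that $D'\neq\emptyset$ is the union of the other components. Let $\rho:D\to D^\flat$ be a morphism which contracts exactly $\Gamma$, to a point $Q$, with $\rho_*\cO_D=\cO_{D^\flat}$.

Then $D^\flat$ is reduced and Gorenstein, $p_a(D^\flat)=p_a(D)$ and $\rho^*\omega_{D^\flat}=\omega_D$. Moreover one of the following holds:
\begin{itemize}
\item[(a)] $\Gamma$ meets $D'$ in two nodes, and $D^\flat$ has two branches at $Q$;
\item[(b)] $\Gamma$ meets $D'$ in one point $R$, and $s(D,R)=s(D^\flat,Q)+1$.
\end{itemize}
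\end{lemma}

\begin{proof}
The ideal $I_\Gamma$ is supported on $D'$, where $\rho$ is finite. So $R^1\rho_*(I_\Gamma\otimes M)=0$ for every line bundle $M$. For $M=\cO_D$ this gives $R^1\rho_*\cO_D=0$, hence the equality of the arithmetic genera. For $M=\omega_D$ it shows that a trivialization of $\omega_D|_\Gamma$ extends over a neighbourhood of $Q$. By duality $\omega_{D^\flat}=\rho_*\omega_D$, so this sheaf is invertible and it pulls back to $\omega_D$.

It follows that the branches of $D^\flat$ at $Q$ are the branches of $D'$ at the points of $\Gamma$, with the conductor exponents they have in $D$. The conductor exponents of $\Gamma$ at its points add up to $\deg\omega_D|_\Gamma+2=2$. If there are two points with exponent one, they are nodes by the proof of Lemma \ref{count}, and we are in case (a). Otherwise there is one point, where $\Gamma$ is a short branch, and we are in case (b).
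\end{proof}

\begin{proposition}\label{forget}
Let $(C,P)$ be a reduced Gorenstein curve singularity of genus $g$ with $s(C,P)\geq5$, and let $\cC\to T$ be a smoothing. There is a germ $(T',0)\subset(T,0)$ of codimension at most $4g+2$ such that, for all $t\in T'$, the fibre $C_t$ has a point with at least five short branches.
\end{proposition}

\begin{proof}
We argue by induction on $s=s(C,P)$. If $s=5$, then $\mu\leq4g+2$ by Lemma \ref{count}, and Proposition \ref{deligne} applies. Assume that $s\geq6$ and that $B_1$ is short.

\smallskip
\emph{Completing the family.} Choose a function $y$ on $\cC$, vanishing at $P$, which is non-constant on every $B_i$ and is a coordinate on $B_1$. For a small disc $U=\{|y|<\epsilon\}$ and a small ball $T$, it presents a representative of $\cC$ as a finite flat cover of $U\times T$. We may assume that this cover is \'etale over $(U\setminus0)\times\{0\}$ and over $\{\epsilon/2<|y|<\epsilon\}\times T$. Over the second set it is a disjoint union of the $r$ standard covers
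$$\{\epsilon/2<|u|^{e_i}<\epsilon\}\times T,\qquad y=u^{e_i},$$
where $e_i$ is the order of $y$ on $B_i$. In particular $e_1=1$.

Glue $(\{|u|^{e_i}>\epsilon/2\}\cup\{\infty\})\times T$ to the $i$-th of them. We obtain a flat family $q:\bar\cC\to T$, finite over $\proj^1\times T$, with sections $p_i=(u=\infty)$ in the smooth locus of $q$. No new singular point has been added. The central fibre $\bar C$ has $r$ rational components and $P$ is its only singular point, so $p_a(\bar C)=g$. The component $\Gamma\supset B_1$ is a $\proj^1$, and $\deg\omega_{\bar C}|_\Gamma=c(B_1)-2=0$. After shrinking $T$, all fibres are connected, reduced and Gorenstein.

\smallskip
\emph{Contracting $\Gamma$.} Put $A=\cO_{\bar\cC}(N(p_2+\dots+p_r))$, and let $M$ be one of $\cO$, $\omega_{\bar\cC/T}$, $\omega_{\bar\cC/T}^{-1}$. On $\bar C$ there is an exact sequence
$$0\to I_\Gamma\otimes M\otimes A\to (M\otimes A)|_{\bar C}\to\cO_\Gamma\to0,$$
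and $A$ is ample on the support of $I_\Gamma$. Hence, for $N\gg0$, the three bundles $M\otimes A$ are globally generated on $\bar C$ and have no $H^1$. After shrinking $T$, the same holds on every fibre $\bar C_t$.

For $j\geq1$ the bundle $A_t^j$ is a quotient of a sum of copies of $A_t$, so $H^1(\bar C_t,A_t^j)=0$. Thus all the sheaves $q_*A^j$ are locally free and commute with base change. Consider the Stein factorization of the morphism defined by $A$,
$$\rho:\bar\cC\to\cC^\flat=\Proj_T\bigoplus_{j\geq0}q_*A^j .$$
Then $\cC^\flat$ is flat over $T$. Each $\rho_t:\bar C_t\to C^\flat_t$ satisfies $\rho_{t*}\cO=\cO$ and contracts exactly the components which contain none of $p_2,\dots,p_r$.

Every component of $\bar C_t$ maps onto $\proj^1$. A contracted one meets the fibre over $\infty$ only at $p_1$, where $y$ has a simple pole. So there is at most one contracted component, and it is isomorphic to $\proj^1$. Both $\omega\otimes A$ and $\omega^{-1}\otimes A$ are globally generated on it, hence $\omega$ has degree zero there. We conclude that each $\rho_t$ is either an isomorphism or a map as in Lemma \ref{contract}. For general $t$ the curve $\bar C_t$ is smooth and connected, and $\rho_t$ is an isomorphism.

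\smallskip
\emph{Induction.} By Lemma \ref{contract}, the germ of $\cC^\flat$ at $\rho(P)$ is a smoothing of a reduced Gorenstein singularity with $s-1$ short branches. This is the only singular point of $C^\flat_0$, whose components are rational and correspond to its branches. So its genus is $p_a(C_0^\flat)=g$.

By induction there is a germ $T'$ of codimension at most $4g+2$ such that $C^\flat_t$, for $t\in T'$, has a point $Q$ with at least five short branches. If $Q$ is the image of a contracted component, case (a) of the Lemma is impossible. Therefore in all cases $\bar C_t$ has a point with at least five short branches. Being singular, this point lies on $C_t$.
\end{proof}

\section{Complete intersections}\label{s_ci}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C=(t_1=\dots=t_{n-1}=0)$ be the given section. Since $Z$ is Cohen--Macaulay, the map $(t_1,\dots,t_{n-1}):Z\to T=(\C^{n-1},0)$ is flat. Since $Z$ is normal, its singular locus does not dominate $T$, and by Sard's theorem the general fibre is smooth. So $Z\to T$ is a smoothing of $C$.

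By flatness, $Z$ is a complete intersection at a point if and only if the fibre through that point is. In particular $C$ is not a complete intersection. Let $\Sigma\subset Z$ be the analytic set where $Z$ is not a complete intersection; it is finite over $T$.

If $s(C,P)\leq4$, then $\mu\leq4g+1$ by Lemma \ref{count}, and we take $T'$ as in Proposition \ref{deligne}. If $s(C,P)\geq5$, we take $T'$ as in Proposition \ref{forget} and use Lemma \ref{four}. In both cases the image of $\Sigma$ contains $T'$. Hence $\dim_P\Sigma\geq(n-1)-(4g+2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dP}]
The singularity $Z$ is Gorenstein, because its section is. Cut the section further by general linear forms. These form a regular sequence on the tangent cone, which stays reduced by Bertini's theorem. We reach a curve section $C$ whose tangent cone is reduced, with Hilbert function $1,d-1,d,d,\dots$.

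Thus $C$ is reduced, it has $d$ smooth branches, and the powers of $\fm_C$ are integrally closed. Comparing the graded pieces of $\cO_C$ and of its normalization gives $\delta=(d-1)+1=d$. So $g(C)=1$. By Lemma \ref{count} all the $d\geq5$ branches are short, and by Lemma \ref{four} $C$ is not a complete intersection. Now apply Theorem \ref{main}.
\end{proof}

\begin{example}\label{grass}
Let $Z$ be the cone over $Gr(2,5)\subset\proj^9$. It is an isolated del Pezzo singularity of degree $5$ and dimension $7$. Hence Theorem \ref{main} for $g=1$ and Corollary \ref{dP} are sharp. The blow-up $X\to Z$ of the vertex has $K_X=4E$, so its nef value for $L=-E$ is $4=n-3$. Thus the bound $n\geq8$ in Theorem \ref{MMP} is sharp as well.
\end{example}

The Hilbert function alone does not bound the dimension, as the next example shows.

\begin{example}
Let $m\geq4$ and let $\varphi(y_1,\dots,y_m)$ be a general form of degree $2m-4$. Let $\C^*$ act on $(w^2=\varphi(y))\subset\C^{m+3}$ with weight $1$ on two further variables $u,v$, weight $-1$ on the $y_i$, and weight $2-m$ on $w$. Let $Z$ be the affine quotient.

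Then $Z$ is a double cover $\Spec(\cO\oplus\omega)$ of the cone over $\proj^1\times\proj^{m-1}$, and the branch divisor is smooth outside the vertex. So $Z$ is an isolated Gorenstein singularity of dimension $n=m+1$ and multiplicity $d=2m$. Its maximal ideal is minimally generated by the $uy_i$, the $vy_i$ and the $wu^jv^{m-2-j}$. The embedding dimension is therefore $3m-1=d+n-2$, and by \cite{Sa} the tangent cone is Gorenstein with $h$-vector $(1,d-2,1)$. But $Z$ is not a complete intersection, since $d<2^{d-2}$, and $n$ is arbitrarily large. Here the tangent cone is not reduced.
\end{example}

\section{Application to MMP with scaling}\label{s_mmp}

In this section we prove Theorem \ref{MMP}. We shrink $Z$ around $P$ whenever needed and use the terminology of \cite{KM}. Since $Z$ is $\Q$-factorial, $\Cl(X)/\Z E=\Cl(Z)$ is torsion. So $\Cl(X)$ has rank one, and $E\equiv-\beta L$ with $\beta>0$. Let $\fb$ be the base ideal of $|L|$; its zero set $\Bs|L|$ lies in $E$.

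We need two non-vanishing theorems. Let $(W,\Delta_W)$ be a projective klt pair and $L$ an ample Cartier divisor such that $L-(K_W+\Delta_W)$ is ample. Then $H^0(W,L)\neq0$ in each of the following cases:
\begin{itemize}
\item $\dim W\leq2$ \cite[Theorem 3.1]{Ka00};
\item $-(K_W+\Delta_W)\equiv\iota L$ with $\iota>0$ and $\iota>\dim W-3$ \cite{Am}.
\end{itemize}

\begin{lemma}\label{ladder}
The pair $(X,\fb^{n-2})$ is klt. Hence $\dim\Bs|L|\leq1$, and every exceptional divisor over $X$ has positive discrepancy for $(X,\fb^{n-3})$.
\end{lemma}

\begin{proof}
Recall that the log canonical threshold of an ideal is at most the codimension of any subvariety in its zero set \cite[18.22]{Ko}.

Suppose that $(X,\fb^{n-2})$ is not klt. For a small rational $\epsilon>0$, the threshold $c$ of $\fb$ with respect to $(X,\epsilon E)$ then satisfies $c<n-2$. Let $\Delta=\epsilon E+cM$, where $M$ is the average of many general members of $|L|$. Let $W$ be a minimal lc centre of $(X,\Delta)$. Then $W\subset\Bs|L|$, so $W$ is projective and $c\leq\codim W$.

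The divisor $L-(K_X+\Delta)\equiv(n-2-c+\epsilon\beta)L$ is $f$-ample. Hence $H^1(X,I_W\otimes L)=0$ by \cite[Theorem 11.1]{Fu}, and so $H^0(W,L)=0$.

On the other hand, by subadjunction \cite{Ka98} there is a klt pair $(W,\Delta_W)$ with
$$-(K_W+\Delta_W)\equiv(n-3-\gamma)L,\qquad\gamma<c .$$
We have $n-3-\gamma>-1$ and $n-3-\gamma>\dim W-3$. So one of the two non-vanishing theorems applies, a contradiction.

The first remark now gives $\codim\Bs|L|>n-2$. Let $F$ be an exceptional divisor over $X$. If $\ord_F\fb=0$, its discrepancy is positive because $X$ is terminal. Otherwise its log discrepancy for $(X,\fb^{n-3})$ is greater than $\ord_F\fb\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MMP}]
\emph{Step 1: the covers.} Let $\Lambda\subset\Cl(X)$ be generated by $K_X$, $L$ and $E$. Write $\Lambda=\Lambda_{\rm tors}\oplus\Z H$ with $H$ $f$-ample, and form the Cox-type ring
$$\cA=\bigoplus_{D\in\Lambda}H^0(X,D)=\bigoplus_{j\in\Z}\cA_j,\qquad\cA_j=H^0(\hat X,jH).$$
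Here $\hat X\to X$ is the abelian cover attached to $\Lambda_{\rm tors}$. It is \'etale in codimension one, so $\hat X$ is terminal and the conclusions of Lemma \ref{ladder} hold for $\fb\cO_{\hat X}$. The pull-back $\hat E$ of $E$ is reduced. For some positive integers $e,b$ we have on $\hat X$
$$-\hat E\sim eH,\qquad L\sim bH,\qquad K_{\hat X}\sim-(n-3)bH .$$

Let $\theta\in\cA_{-e}$ be the equation of $E$. The ring $\cA/(\theta-1)=\bigoplus_{D\in\Lambda/\Z E}\cO_Z(D)$ defines a normal Galois cover $\tilde Z\to Z$, \'etale in codimension one, with group $G=\operatorname{Hom}(\Lambda/\Z E,\C^*)$. Since $\Lambda/\Z E$ embeds in the local class group of $Z$, there is a single point $0\in\tilde Z$ over $P$. The grading modulo $e$ gives a subgroup $\mu_e\subset G$, and $\hat X$ is birational over $\hat Z=\tilde Z/\mu_e=\Spec\cA_0$. The components of $\hat E$ have discrepancy $(n-3)b/e$ over $\hat Z$, and $\hat Z$ is terminal.

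\smallskip
\emph{Step 2: the ladder.} Take general $z_1,\dots,z_{n-3}\in H^0(X,L)\subset\cA_b$. Put $X_i=(z_1=\dots=z_i=0)\subset\hat X$ and $S_i=\hat E\cap X_i$.

The base locus has dimension at most one, and $\hat X$ is Cohen--Macaulay and smooth in codimension two. So by Bertini's theorem $X_i$ is normal of dimension $n-i$, and $S_i$ is generically reduced of pure dimension $n-i-1$. Adjunction on a log resolution of $\fb$, together with Lemma \ref{ladder}, shows that $X_i$ is terminal. The sheaves $\cO_{\hat X}(jH)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}. Hence they restrict to the divisorial sheaves $\cO_{X_i}(jH)$, and $S_i$ is reduced. Since $K_{X_i}\sim-(n-3-i)bH$, Kawamata--Viehweg vanishing gives
\begin{equation}\label{KV}
H^k(X_i,jH)=0\quad\text{for }k>0,\ j\geq-(n-3-i)b .
\end{equation}

Let $\cF_{i,j}=\cO_{X_i}(jH)/\theta\,\cO_{X_i}((j+e)H)$, a Cohen--Macaulay sheaf of rank one on $S_i$. It has no sections for $j<0$, because $H$ is ample. For $i\leq n-4$ there are exact sequences
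$$0\to\cF_{i,j-b}\xrightarrow{\ z_{i+1}\ }\cF_{i,j}\to\cF_{i+1,j}\to0,$$
and $H^1(\cF_{i,j-b})=0$ for $j\geq0$ by (\ref{KV}). Likewise $\bigoplus_jH^0(\cF_{0,j})=\cA/(\theta)$. Therefore $\cA/(\theta)$ is non-negatively graded and $z_1,\dots,z_{n-3}$ is a regular sequence on it.

The threefold $Y=X_{n-3}$ is terminal with $K_Y\sim0$. So $\Q$-Cartier Weil divisors on $Y$ are Cartier \cite[Lemma 5.1]{Ka88}. Thus $S=S_{n-3}$ is a reduced Gorenstein projective surface, $H|_S$ is an ample line bundle, $\omega_S=\cO_S(-eH)$, and
\begin{equation}\label{quot}
\cA/(\theta,z_1,\dots,z_{n-3})=R:=\bigoplus_{j\geq0}H^0(S,jH).
\end{equation}
The ring $R_0$ is a quotient of $\cA_0$ supported at one point, so $S$ is connected.

\smallskip
\emph{Step 3: the ring $R$.} If $e=1$, then $S$ is a reduced Gorenstein del Pezzo surface, of degree $d=H^2$. Its anticanonical ring is known; see \cite{HW} for normal surfaces and \cite[Corollary 4.10]{Re} for the others, reducible ones included. It is Gorenstein, and a general element of $R_1$ is not a zero divisor. For $d=1,2,3,4$ it is a complete intersection, with generators and equations as in rows $(3)$, $(4)$, $(5)$, $(6)$ respectively. For $d\geq5$ it is generated in degree one, with $h$-vector $(1,d-2,1)$. In this last case its ideal is generated by quadrics, and their syzygies are generated by linear ones, by self-duality of the minimal resolution.

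Let $e\geq2$. By (\ref{KV}), $H^k(S,jH)=0$ for $k>0$ and $j\geq0$. With Serre duality this gives $\chi(S,jH)=1+\frac12j(j+e)H^2$.

We claim that $H^1(Y,-H)=0$. By local duality $H^1_S(Y,-H)$ is dual to the completion of $H^2(Y,H)=0$. Moreover $Y\setminus S$ is the complement of a point in the canonical threefold $\Spec H^0(\cO_Y)$. On this threefold $\cO(-H)$ is Cohen--Macaulay, so $H^1(Y\setminus S,-H)=0$. The claim follows.

Since also $H^2(Y,(e-1)H)=0$, we get $H^1(S,-H)=0$. The groups $H^0(S,-H)$ and $H^2(S,-H)=H^0(S,(1-e)H)^*$ vanish too. Hence $\chi(S,-H)=0$, that is $(e-1)H^2=2$.

Recall that an irreducible polarized surface has $h^0(H)\leq H^2+2$. If equality holds and $H^2\leq2$, it is a plane or a quadric \cite{Fuj}. For $e=3$ we have $H^2=1$ and $h^0(H)=3$, so $S=\proj^2$ and $R$ is as in row $(1)$. For $e=2$ we have $H^2=2$ and $h^0(H)=4$, so $S$ is a quadric if it is irreducible.

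Otherwise $S=S'\cup S''$, where $S'$ and $S''$ have degree one and meet along a curve. A non-zero section of $H$ vanishing on $S'$ has a prescribed divisor on the normalization of $S''$, so it is unique up to a scalar. Hence $H^0(S,H)$ restricts to a three-dimensional space on $S'$, and likewise on $S''$. So $|H|$ embeds the two components as distinct planes in $\proj^3$. The resulting map from $S$ to a reducible quadric is an isomorphism, because the Hilbert polynomials agree. In both cases $R$ is as in row $(2)$.

\smallskip
\emph{Step 4: the weighted blow-up.} Let $F^j\subset\cO_{\tilde Z}$ be the image of $\bigoplus_{i\geq j}\cA_i$. Then $F^0=\cO_{\tilde Z}$, $F^1=\fm_0$, and the associated graded ring is $\cA/(\theta)$.

Choose $\Lambda$-homogeneous elements $x=(x_1,x_2,\dots)$ of $\cA$ which lift minimal generators of $R$. Let $w$ be their degrees and $\sigma=(w,b,\dots,b)$. By (\ref{quot}), $x$ and $z$ generate $\cA/(\theta)$. So $F^j=I^\sigma(j)\cO_{\tilde Z}+F^k$ for all $k\geq j$. Since $H$ is ample, $\bigoplus_{j\geq0}\cA_j$ is finitely generated, and thus $F^k\subset\fm_0F^j$ for $k\gg0$. By Nakayama's lemma
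$$F^j=I^\sigma(j)\cO_{\tilde Z}.$$
In particular $(x,z)$ embeds the germ $(\tilde Z,0)$ in some $\C^N$, on which $G$ acts diagonally. The $G$-invariant part of $F^{je}$ is $f_*\cO_X(-jE)$. Therefore $f$ is the $\sigma$-blow-up of $\tilde Z/G$.

Since $z$ is a regular sequence, the equations $g_i(x)$ of $R$ and their syzygies lift to $\cA/(\theta)$, and from there to $\tilde Z$. So $\tilde Z$ is defined by semi-invariant functions $\Phi_i(x,z)$, where $\Phi_i$ has the same weight as $g_i$, and $g_i$ is the initial form of $\Phi_i(x,0)$.

\smallskip
\emph{Step 5: the bound on $b$.} Suppose that $b$ exceeds the value in the table. We construct an integer $0<b'<b$ and a divisor $F$ over the closed point of $\hat Z$ with
\begin{equation}\label{F}
a(F,\hat Z)=(n-3)b'/e,\qquad \ord_F(\cA_b)\geq b'/e .
\end{equation}
This is impossible. Indeed $K_{\hat X}+(n-3)L\sim0$, so the discrepancy of $F$ for $(\hat X,\fb^{n-3})$ is at most $a(F,\hat Z)-(n-3)\ord_F(\cA_b)\leq0$. By Lemma \ref{ladder}, $F$ is then a component of $\hat E$. But these have discrepancy $(n-3)b/e$.

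In rows $(1)$--$(6)$ put $b'=b-e$ and $\sigma'=(w,b',\dots,b')$. The value $b'=0$ could occur only in row $(1)$, with $b=3$. Then $\hat Z=\C^3/\Z_3(1,1,1)\times\C^{n-3}$ would not be terminal. So $b'>0$.

Let $D<b$ be the weight of the equations, if there are any. A monomial of $\Phi_i$ which involves $z$ has $\sigma'$-weight at least $b'>D-e$. This weight is congruent to $D$ modulo $e$, so it is at least $D$. Hence the $\sigma'$-initial form of $\Phi_i$ has weight $D$ and reduces to $g_i$ modulo $z$. These forms therefore define a reduced complete intersection, on which a general form of weight one is not a zero divisor.

By adjunction, a component $\tilde F$ of the exceptional divisor of the $\sigma'$-blow-up of $\tilde Z$ has log discrepancy
$$\sum w_k+(n-3)b'-\sum\deg g_i=e+(n-3)b'.$$
The group $\mu_e$ acts with weights $\sigma'$, so it is ramified to order $e$ along $\tilde F$. Moreover $I^\sigma(b)\subset I^{\sigma'}(b')$. So the image $F$ of $\tilde F$ satisfies (\ref{F}).

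It remains to treat $e=1$, $d\geq5$. Assume $b\geq2$. The linear part of $\Phi_i$ is a form $\lambda_i(z)$. A linear syzygy $\sum\ell_i(x)g_i=0$ lifts to a relation $\sum a_i\Phi_i=0$, where $a_i\in\fm_0$ has linear part $\ell_i(x)+\nu_i(z)$. The terms bilinear in $x$ and $z$ give $\sum\ell_i(x)\lambda_i(z)=0$. So, for each value of $z$, the assignment $g_i\mapsto\lambda_i(z)$ is a homomorphism of degree $-2$ from the ideal of $R$ to $\C[x]$. This ideal has height at least two, so the homomorphism is zero, and $\lambda_i=0$.

Thus the $\Phi_i$ have quadratic initial forms $g_i'\equiv g_i$ modulo $z$, and $\sum(\ell_i+\nu_i)g_i'=0$. All syzygies of the $g_i$ lift to the $g'_i$, and then to the $\Phi_i$. Hence $\C[x,z]/(g_i')$ is the tangent cone of $\tilde Z=\hat Z$, and $z$ is a regular sequence on it with quotient $R$. So the exceptional divisor $E'$ of the blow-up of $0$ is reduced, with $\omega_{E'}=\cO_{E'}(2-n)$. By adjunction and the negativity lemma its components have discrepancy $n-3$. This is (\ref{F}) with $b'=1$.

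We conclude that $b=1$. Then $\cA/(\theta)$ is the tangent cone of $\tilde Z$, and by (\ref{quot}) $\tilde Z$ is del Pezzo of degree $d$. This is row $(7)$.

\smallskip
\emph{Step 6: isolated singularities.} Assume that $P$ is isolated and $n\geq8$. By purity $\tilde Z\to Z$ is \'etale outside $P$. So $\tilde Z\setminus0$ is smooth and $G$ acts freely on it. Corollary \ref{dP} then excludes row $(7)$.

All the $z_i$ have the same character. An element of its kernel fixes $\tilde Z\cap(x=0)$, which has dimension at least $(n-3)-2>0$. So the kernel is trivial, and $G$ is cyclic.
\end{proof}

\end{document}
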